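\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Ran}{\R_{\mathrm{an}}}
\newcommand{\Rae}{\R_{\mathrm{an,exp}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
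\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sym}{Sym}

\title{Small values of Siegel modular forms at CM points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a nonzero Siegel modular form, we bound its value at a CM point from below by a fixed power of $\Delta^{-1}e^{-y}$, where $\Delta$ is the discriminant of the point and $y$ is its depth in the cusp. Away from finitely many proper special subvarieties, the bound fails for only $O(T^\epsilon)$ points with $\Delta\leq T$, uniformly over all forms of a given weight. As a corollary, Galois orbits of CM points do not concentrate near subvarieties of $\cA_g$ at this scale.

These results are deduced from a refinement of the Pila--Wilkie theorem in which the semialgebraic pieces have polynomially large diameter. The refinement also extends Habegger's theorem on approximations to definable sets from polynomially bounded structures to all o-minimal structures.
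\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Lower bounds at CM points}
Let $\pi:\bH_g\to\cA_g(\C)$ be the uniformization of the moduli space of principally polarized abelian varieties of dimension $g$, and let $\cF\subset\bH_g$ be Siegel's fundamental domain. For a CM point $x\in\cA_g$, let $\Delta(x)$ be the absolute value of the discriminant of the center of its endomorphism ring. Choose $\tau_x\in\cF$ above $x$ and put $y(x)=\tr\im\tau_x$. Let $M_k$ be the complex vector space of modular forms of weight $k$ for $\Sp_{2g}(\Z)$, with a fixed norm $\|\cdot\|$.

The Andr\'e--Oort conjecture for $\cA_g$, proved by Tsimerman \cite{Tsi}, describes the CM points at which a form $f\in M_k$ vanishes. We are interested in those at which it nearly vanishes.

\begin{theorem}\label{main}
Let $g,k\geq1$. There is a finite union $Z$ of proper special subvarieties of $\cA_g$ with the following property. For every $\epsilon>0$ there are $c,\lambda>0$ such that, for every nonzero $f\in M_k$ and every $T\geq1$, the inequality
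\begin{equation}\label{mainineq}
|f(\tau_x)|>\|f\|\,\bigl(\Delta(x)\,e^{y(x)}\bigr)^{-\lambda}
\end{equation}
holds for all but at most $cT^\epsilon$ of the CM points $x\notin Z$ with $\Delta(x)\leq T$.
\end{theorem}

The set $Z$ is needed because $f$ may vanish along a special subvariety, and the factor $e^{y(x)}$ is needed because $f$ may be a cusp form. Some exceptional points must also be allowed, since $f$ can be chosen to vanish at any given point when $\dim M_k\geq2$. For a fixed form with algebraic coefficients, it is natural to ask whether \eqref{mainineq} holds at \emph{every} CM point at which $f$ does not vanish. We do not prove this.

Theorem \ref{main} is an archimedean counterpart to the problem of Tate and Voloch \cite{TV}. At a finite place, lower bounds for the distance from ordinary CM points to a subvariety are due to Habegger \cite{HabTV} for powers of the modular curve, and to Qiu \cite{Qiu} for Siegel modular varieties. At an archimedean place, Liouville's inequality applies only to forms with algebraic coefficients, and the bound it gives is exponentially small in the degree of $x$. The closest earlier work is Habegger's paper \cite{Hab}, which treats the analogous question for sums of roots of unity of prime order, outside a sparse set of primes. See \cite{Cheng} for recent work on that question.

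\subsection{Galois orbits and Jacobians}
Our first application strengthens the non-density statement in the Andr\'e--Oort conjecture. The point $x$ need not lie on the subvariety: it is enough that a few of its conjugates come close to it.

\begin{corollary}\label{galois}
Let $V\subsetneq\cA_g$ be a closed subvariety over $\C$ and let $\epsilon>0$. There are $\lambda>0$ and a finite union $Z'$ of proper special subvarieties such that every CM point $x\notin Z'$ has fewer than $[\Q(x):\Q]^\epsilon$ Galois conjugates $x'$ satisfying
\begin{equation}\label{near}
\dist\bigl(\tau_{x'},\pi^{-1}(V)\bigr)\leq\bigl(\Delta(x')\,e^{y(x')}\bigr)^{-\lambda}.
\end{equation}
Moreover, the total number of CM points $x'\notin Z'$ with $\Delta(x')\leq T$ which satisfy \eqref{near} is $O(T^\epsilon)$.
\end{corollary}

For instance, one may take for $V$ the closure of the Torelli locus when $g\geq4$, or of the hyperelliptic locus when $g=3$. Outside $Z'$ and a set of $O(T^\epsilon)$ points, a CM period matrix with $\Delta\leq T$ then differs from the period matrix of every Jacobian, respectively every hyperelliptic Jacobian, within its first $O(\log\Delta+y)$ digits.

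\subsection{Algebraic points on definable sets}
The above results belong to the broader setting of point counting in o-minimal expansions of the real field. For $X\subset\R^n$, let $X(e,T)$ be the set of points of $X$ whose coordinates are algebraic of degree at most $e$ and of absolute multiplicative height at most $T$. Let $X^{\mathrm{alg}}$ be the union of the connected semialgebraic subsets of $X$ of positive dimension. If $X$ is definable, then all but $O(T^\epsilon)$ points of $X(e,T)$ lie in $X^{\mathrm{alg}}$, by Pila--Wilkie \cite{PW} and Pila \cite{Pila}.

Habegger \cite{Hab} proved a version of this for points within a negative power of $T$ of $X$, provided that the structure is polynomially bounded. As he observes, this proviso cannot simply be dropped: the graph of $e^{-1/u}$ passes within $e^{-T/2}$ of the points $(1/m,0)$ with $T/2\leq m\leq T$. However, the structure $\Rae$, in which modular forms are definable, is not polynomially bounded.

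We remove the proviso by proving a statement of a different shape. A subset of $\R^n$ has \emph{complexity at most $d$} if it is a Boolean combination of at most $d$ sets $\{P>0\}$, where the $P$ are real polynomials of degree at most $d$. For a compact set $K$ and $x\in K$, put $\rad(K,x)=\max_{z\in K}|z-x|$.

\begin{definition}
A point $x\in X$ is \emph{$(d,r)$-algebraic in $X$} if there is a compact connected set $K$ of complexity at most $d$ such that $x\in K\subset X$ and $\rad(K,x)=r$.
\end{definition}

\begin{theorem}\label{count}
Let $n,e\geq1$ and $0<\epsilon\leq1$. There are positive integers $d$ and $\lambda$, depending only on $n,e,\epsilon$, with $\lambda=O_{n,e}(\epsilon^{1-n})$, such that the following holds. Let $X\subset\R^m\times\R^n$ be definable in an o-minimal expansion of the real field. Then there is $c>0$ such that, for every $a\in\R^m$ and every integer $T\geq2$, all but at most $cT^\epsilon$ points of $X_a(e,T)$ are $(d,T^{-\lambda})$-algebraic in $X_a$.
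\end{theorem}

Note that $\lambda$ depends neither on $X$ nor on the structure. The theorem has content even when the fibers $X_a$ are open, so that $X_a^{\mathrm{alg}}=X_a$. Applied to the neighborhoods of a compact set, it gives the following.

\begin{corollary}\label{approx}
Let $X\subset\R^n$ be compact and definable in an o-minimal expansion of the real field, and let $e\geq1$ and $\epsilon>0$. There is a definable function $\psi:(0,1)\to(0,1]$ such that, for integers $T\geq 2$, all but $O(T^\epsilon)$ of the points $x\in\R^n(e,T)$ with $\dist(x,X)<\psi(1/T)$ satisfy $\dist(x,X^{\mathrm{alg}})<1/T$.
\end{corollary}

In a polynomially bounded structure, $\psi(t)$ exceeds a power of $t$ near $0$, and we recover a form of Habegger's theorem.

\subsection{Strategy of the proof}
Let $X$ be the part of $\cF$ on which $f$ is very small. The argument has four steps.
\begin{enumerate}
\item Algebraic points close to a definable set of dimension $j$ lie on few algebraic sets $V$ of dimension at most $j$. This is the method of Bombieri--Pila \cite{BP} and Pila--Wilkie, in the approximate form due to Habegger \cite{Hab}. We include a proof in order to keep track of the exponents.
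\item Let $x\in V\cap X$, and follow $V$ from $x$ out to distance $T^{-\lambda}$. If this can be done without leaving $X$, we obtain the piece required in Theorem \ref{count}. Otherwise $x$ is close to the boundary of $V\cap X$ in $V$, or lies on a small component of $V$. In both cases $x$ is close to a definable set of dimension less than $j$, and we return to (1). This induction uses no \L ojasiewicz inequality, which is why it works in every o-minimal structure.
\item It remains to see that $f$ cannot be very small along a whole piece. A piece has bounded diameter, so this is a question about $f$ on a single small ball. In Fourier coordinates, the restrictions of $f$ to such balls form a family definable in $\Ran$. The Ax--Lindemann theorem and polynomial boundedness then show that the piece is close to $\pi^{-1}(Z)$.
\item An algebraic point which is that close to $\pi^{-1}(Z)$ lies on it.
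\end{enumerate}
The order of these steps matters. The depth $y(x)$ can be as large as a power of $\Delta(x)$, so cutting $\cF$ into small balls \emph{before} counting would cost a power of $T$.

\subsection{Organization of the paper}
In \S\ref{general} we collect the facts on definable sets that we use. Theorem \ref{count} is proved in \S\ref{counting}. In \S\ref{siegel} we construct $Z$ and establish the two inequalities needed for steps (3) and (4). We prove Theorem \ref{main} in \S\ref{proof}, and the two corollaries in \S\ref{applications}.

\subsection{Notations}
\begin{enumerate}
\item The norm $|\cdot|$ on $\R^n$ is the supremum norm, $\dist$ is the associated distance, and $B(x,r)$ is the closed ball. The distance to the empty set is $+\infty$.
\item We identify $\Sym_g(\C)$ with $\R^{g(g+1)}$ through the real and imaginary parts of the entries. For $\tau\in\bH_g$ we put $y(\tau)=\tr\im\tau$.
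\item For $X\subset\R^m\times\R^n$ and $a\in\R^m$, the fiber of $X$ over $a$ is $X_a$.
\end{enumerate}

\section{General results on definable sets}\label{general}
In this section we state the standard results which will be used later. We use cell decomposition and definable choice freely, see \cite{vdD}. We also use the inequality $\dim(\overline Y\setminus Y)<\dim Y$ for nonempty definable sets $Y$ \cite[Chapter 4, (1.8)]{vdD}.

\subsection{Semialgebraic families}\label{semialg}
The subsets of $\R^n$ of complexity at most $d$ are the fibers of a semialgebraic family. Conversely, the fibers of a semialgebraic family have bounded complexity. By decomposing the total space into cells, we see that the connected components of the fibers have bounded complexity as well. By choosing a point in each nonempty fiber of each cell, we obtain a semialgebraic family of finite subsets of the fibers which meet all of their connected components.

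\begin{theorem}[{\cite{LS}}]\label{hausdorff}
For all $n$ and $d$ there is $d'$ with the following property. If compact subsets of $\R^n$ of complexity at most $d$ converge in the Hausdorff metric to a compact set $K$, then $K$ has complexity at most $d'$.
\end{theorem}

Recall that a uniformly bounded sequence of nonempty compact connected sets has a subsequence which converges in this metric, and that the limit is connected.

\subsection{Parametrization}
The following is the o-minimal version of the Yomdin--Gromov lemma.

\begin{theorem}[{\cite[\S5]{PW}}]\label{param}
Let $W\subset\R^m\times[-1,1]^n$ be definable, with fibers of dimension at most $j$, and let $b\geq1$. There is $J$ such that each fiber $W_a$ is covered by the images of at most $J$ maps $\phi:(0,1)^j\to[-1,1]^n$ of class $C^b$ whose partial derivatives of order at most $b$ are bounded by $1$.
\end{theorem}

\subsection{The structures $\Ran$ and $\Rae$}\label{structures}
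The structure $\Ran$ is o-minimal and polynomially bounded \cite{vdDan}. In particular, a positive function definable in $\Ran$ on an interval $(0,t_0]$ exceeds a power of $t$ near $0$. The structure $\Rae$ is o-minimal, and every set definable in it is a finite union of connected real analytic submanifolds \cite{vdDM}.

\section{The counting theorem}\label{counting}
The goal of this section is to prove Theorem \ref{count}. In \S\ref{auxiliary} we construct the auxiliary algebraic sets, and in \S\ref{descent} we carry out the induction on dimension. Fix $n,e,\epsilon$ as in the theorem and put
\[
E=e^n,\quad A=(n+1)E+2,\quad s=\lceil n^2A/\epsilon\rceil,\quad D=A\,n!\,s^{n-1},\quad\lambda=AD.
\]
Then $\lambda=O_{n,e}(\epsilon^{1-n})$. Throughout, $T\geq2$ is an integer and $r=T^{-\lambda}$. Implied constants may depend on the definable families, but not on their parameters or on $T$.

For $0\leq j<n$, let $\cV_j$ be the collection of sets
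\[
V=\{x\in\R^n: P_I(x)=0\text{ for all }I\subset\{1,\dots,n\}\text{ with }|I|=j+1\},
\]
where each $P_I$ is a nonzero real polynomial of degree at most $D$ in the variables $(x_i)_{i\in I}$. Let $\cV_n=\{\R^n\}$. Each $\cV_j$ is a semialgebraic family of closed sets. Its members have dimension at most $j$, since none of their coordinate projections to $\R^{j+1}$ has an interior point.

\subsection{Auxiliary polynomials}\label{auxiliary}

\begin{lemma}\label{aux}
Let $0\leq j\leq n$ and let $W\subset\R^m\times[-1,1]^n$ be definable, with fibers of dimension at most $j$. The points $x\in[-1,1]^n(e,T)$ with $\dist(x,W_a)\leq r$ are covered by $O(T^{jA/s})$ members of $\cV_j$.
\end{lemma}

\begin{proof}
We may assume that $j<n$. By Northcott's theorem we may also assume that $T$ is large. Apply Theorem \ref{param} with $b=Ds$, and divide $(0,1)^j$ into $O(T^{jA/s})$ cubes of side at most $T^{-A/s}$. Fix a chart $\phi$ and a cube $U$. It suffices to find, for each $I$ of size $j+1$, a polynomial $P_I$ which vanishes at every point of $[-1,1]^n(e,T)$ within $r$ of $\phi(U)$.

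The number $L$ of monomials of degree at most $D$ in $j+1$ variables is at least $D^{j+1}/n!$. The number $M$ of partial derivatives of order less than $Ds$ in $j$ variables is at most $(Ds)^j$. By the choice of $D$ we have $L\geq AM$.

Put $R=T^D$. The derivatives of order less than $Ds$ of $P\circ\phi$ at the center of $U$ are $M$ linear forms in the coefficients of $P$, and these forms have coefficients $O(1)$. There are $(R+1)^L>R^{AM}$ polynomials with coefficients in $\{0,\dots,R\}$. Divide the range of each linear form into $R^A$ equal intervals. The box principle gives a nonzero integer polynomial $P$, with coefficients at most $R$ in absolute value, for which all $M$ derivatives are $O(R^{1-A})$.

The derivatives of $P\circ\phi$ of order $Ds$ are $O(R)$. By Taylor's formula, on $U$ we have
\[
P\circ\phi=O\bigl(R^{1-A}+R\,(T^{-A/s})^{Ds}\bigr)=O(R^{1-A}).
\]
The gradient of $P$ on $[-1,1]^n$ is $O(R)$, and $r=R^{-A}$. Hence $P(x)=O(R^{1-A})$ for every $x\in[-1,1]^n$ within $r$ of $\phi(U)$.

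If moreover $x\in\R^n(e,T)$, then $P(x)$ has degree at most $E$ and height at most $LR\,T^{nD}=LR^{n+1}$. If $P(x)\neq0$, Liouville's inequality gives
\[
|P(x)|\geq(LR^{n+1})^{-E}=L^{-E}R^{2-A}.
\]
This is impossible for large $T$, so we may take $P_I=P$.
\end{proof}

\subsection{Descent to the boundary}\label{descent}
By \S\ref{semialg}, there is $d_0$, depending only on $n$ and $D$, which bounds the complexity of every connected component of $V\cap B$, for every $V\in\bigcup_j\cV_j$ and every closed ball $B$. We also fix finite sets $S(V)\subset V$ which meet every connected component of $V$ and which depend semialgebraically on the coefficients defining $V$. For $Y\subset\R^n$, put
\[
\partial_VY=\overline{V\cap Y}\cap\overline{V\setminus Y}.
\]

\begin{lemma}\label{trichotomy}
Let $Y\subset[-1,1]^n$, let $V\in\cV_j$ and let $x\in V\cap Y$. If $x$ is not $(d_0,r)$-algebraic in $Y$, then $x$ lies within $r$ of the set
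\[
W(Y,V)=\bigl(\partial_VY\cup S(V)\bigr)\cap[-1,1]^n.
\]
If $Y$ is definable and $j\geq1$, then $\dim W(Y,V)\leq j-1$.
\end{lemma}

\begin{proof}
Let $K$ be the connected component of $V\cap B(x,r)$ which contains $x$. It is compact. If $K$ meets $\partial_VY$, we are done. Otherwise the closed sets $\overline{V\cap Y}$ and $\overline{V\setminus Y}$ cover $K$ and are disjoint on $K$. Since $K$ is connected, it follows that $K\subset Y$.

As $x$ is not $(d_0,r)$-algebraic in $Y$, we have $\rad(K,x)<r$. The set $K$ is open in $V\cap B(x,r)$, which has finitely many components, and it lies in the interior of the ball. So $K$ is open and closed in $V$. It therefore contains a point of $S(V)$, and this point lies in $Y\subset[-1,1]^n$. This proves the first claim.

Write $Y_1=V\cap Y$ and $Y_2=V\setminus Y$. Then $\partial_VY\subset(\overline{Y_1}\setminus Y_1)\cup(\overline{Y_2}\setminus Y_2)$, which has dimension less than $j$. The second claim follows because $S(V)$ is finite.
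\end{proof}

\begin{proposition}\label{induction}
Let $0\leq j\leq n$ and let $X,W\subset\R^m\times[-1,1]^n$ be definable, with $\dim W_a\leq j$ for all $a$. The number of $x\in X_a(e,T)$ with $\dist(x,W_a)\leq r$ which are not $(d_0,r)$-algebraic in $X_a$ is $O(T^{jnA/s})$.
\end{proposition}

\begin{proof}
We argue by induction on $j$, for all $m$, $X$ and $W$ at once. By Lemma \ref{aux}, the points in question lie on $O(T^{jA/s})$ sets $V\in\cV_j$. If $j=0$, each $V$ has at most $D^n$ points and we are done.

Let $j\geq1$. By Lemma \ref{trichotomy}, those which lie on a given $V$ are within $r$ of $W(X_a,V)$. The sets $W(X_a,V)$ form a definable family with fibers of dimension at most $j-1$, whose parameters are $a$ and the coefficients defining $V$. We regard $X$ as a family over the same parameter space. By induction, each $V$ contributes $O(T^{(j-1)nA/s})$ points, uniformly in $a$ and $V$. We conclude by summing over $V$.
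\end{proof}

\subsection{Proof of Theorem \ref{count}}
Suppose first that all fibers of $X$ lie in $[-1,1]^n$. Then the theorem, with $d=d_0$, is Proposition \ref{induction} for $j=n$ and $W=X$, since $n^2A/s\leq\epsilon$.

In general, for $I\subset\{1,\dots,n\}$, let $C_I$ be the set of $x$ such that $|x_i|>1$ exactly when $i\in I$. Let $\iota_I$ invert the coordinates indexed by $I$. This map preserves degrees and heights, sends $C_I$ into $[-1,1]^n$, and does not increase distances on $C_I$. We apply the bounded case to the $2^n$ families $\iota_I(X_a\cap C_I)$ and transport the resulting pieces back. Thus all but $O(T^\epsilon)$ points $x\in X_a(e,T)$ lie in a compact connected set $K\subset X_a$ with $\rad(K,x)\geq r$, whose complexity is bounded in terms of $n$ and $d_0$.

Let $K'$ be the connected component of $K\cap B(x,r)$ which contains $x$. If $\rad(K',x)<r$, then $K'$ is open and closed in $K$, so $K'=K$, a contradiction. Hence $\rad(K',x)=r$. By \S\ref{semialg}, the complexity of $K'$ is at most some $d$ which depends only on $n$ and $d_0$. \qed

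\begin{remark}
The radius cannot be taken independent of $T$. For large $T$, the strip $\{0\leq u\leq1,\ |v-e^u|\leq3/T\}$ contains at least $T$ rational points of height at most $T$. By Theorem \ref{hausdorff}, pieces of fixed radius and bounded complexity in these strips would accumulate on a semialgebraic curve in the graph of the exponential function.
\end{remark}

\section{Siegel modular forms near the boundary}\label{siegel}
We keep the notations of the introduction. We fix $g$ and $k$, put $n=g(g+1)/2$, and let $\bS$ be the unit sphere of $M_k$, which we may assume to be nonempty. This section is organized as follows. In \S\ref{charts} we describe modular forms on small balls centered in $\cF$. In \S\ref{locus} we construct $Z$. In \S\ref{inequalities} we prove the two inequalities.

\subsection{Fourier coordinates}\label{charts}
We recall some facts from reduction theory, see \cite[Chapter I]{Kli}. The set $\cF$ is semialgebraic. On it, the real part of $\tau$ is bounded, the diagonal entries of $\im\tau$ are at least $\sqrt3/2$, and $\im\tau\geq c_0\,\mathrm{Id}$ for some $c_0>0$. Moreover, $\im\tau$ lies in the closed Minkowski cone, which is a rational polyhedral cone of positive semidefinite matrices.

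Subdivide this cone into finitely many cones $\sigma$, each generated by a $\Z$-basis $B_1,\dots,B_n$ of $\Sym_g(\Z)$. Let $\cF_\sigma=\{\tau\in\cF:\im\tau\in\sigma\}$. For a given $\sigma$ and $\tau=\sum t_jB_j\in\Sym_g(\C)$, put
\[
q_j(\tau)=e^{2\pi it_j},\qquad q(\tau)=(q_1(\tau),\dots,q_n(\tau))\in(\C^\times)^n.
\]
Since $\tr B_j\geq1$, we have
\begin{equation}\label{qbound}
e^{-2\pi y(\tau)}\leq|q_j(\tau)|\leq1\qquad\text{for }\tau\in\cF_\sigma.
\end{equation}
The Fourier expansion of a modular form $f$ is indexed by positive semidefinite half-integral matrices $N$, and for these $\tr(NB_j)\in\Z_{\geq0}$. Hence $f(\tau)=f^\sigma(q(\tau))$, where $f^\sigma$ is a power series which converges absolutely at $q(\tau)$ for every $\tau\in\bH_g$.

\begin{lemma}\label{chart}
There are $r_0\in(0,1/4]$ and compact semialgebraic sets $Q_\sigma\subset\C^n$ containing $q(\cF_\sigma)$ with the following properties.
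\begin{enumerate}
\item If $\tau\in\Sym_g(\C)$ and $q(\tau)\in Q_\sigma$, then $B(\tau,r_0)\subset\bH_g$.
\item For every modular form $f$, of any weight, the function $(q,w)\mapsto f^\sigma(q\cdot q(w))$ on $Q_\sigma\times B(0,r_0)$ is continuous and definable in $\Ran$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\eta>0$ such that $\im\tau-3\eta\sum B_j$ is positive definite for all $\tau\in\cF$ and all $\sigma$. For $\tau\in\cF_\sigma$ and $l\in\{1,2,3\}$, let $P_l(\tau)$ be the open polydisc centered at $0$ with radii $e^{2\pi l\eta}|q_j(\tau)|$. Every $f^\sigma$ converges on $P_3(\tau)$. Since the $B_j$ are positive semidefinite, we also have $q^{-1}(P_3(\tau))\subset\bH_g$.

The closure of $q(\cF_\sigma)$ is compact. It is covered by the $P_1(\tau)$, because the limit of a convergent sequence $q(\tau_m)$ lies in $P_1(\tau_m)$ for large $m$. Let $Q_\sigma$ be the union of the closures of the members of a finite subcover. Choose $r_0$ so small that $|t_j|\leq\eta$ whenever $w=\sum t_jB_j$ lies in $B(0,r_0)$. For such $w$, multiplication by $q(w)$ maps $\overline{P_1(\tau)}$ into $\overline{P_2(\tau)}$, which is a compact subset of $P_3(\tau)$. Both claims follow.
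\end{proof}

Put $\cF^+=\cF+B(0,r_0)$. The restriction of $q$ to $\cF_\sigma$ is definable in $\Rae$. By the lemma, every modular form is therefore bounded on $\cF^+$ and definable there in $\Rae$. Definability of this kind was first proved by Peterzil and Starchenko \cite{PS}.

\subsection{The exceptional locus}\label{locus}
Each $\tau\in\bH_g$ defines a Hodge structure on $H=\Q^{2g}$. A \emph{Hodge locus} is the set of $\tau$ at which a given tensor $v\in H^{\otimes m}\otimes(H^\vee)^{\otimes m}$ is a Hodge class, that is, lies in $F^0_\tau$. The filtration $F_\tau$ is the translate of a fixed rational filtration by $\left(\begin{smallmatrix}1&\tau\\0&1\end{smallmatrix}\right)$. So a Hodge locus is the zero set in $\bH_g$ of finitely many polynomials with rational coefficients in the entries of $\tau$.

There are countably many Hodge loci, and they are permuted by $\Sp_{2g}(\Z)$. We call one \emph{proper} if it is not all of $\bH_g$. The image in $\cA_g$ of a proper Hodge locus is a finite union of proper special subvarieties.

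\begin{lemma}\label{baire}
A subset of $\bH_g$ which is definable in $\Rae$ and covered by a collection of Hodge loci is covered by finitely many of them.
\end{lemma}

\begin{proof}
By \S\ref{structures}, we may assume that the set is a connected real analytic manifold. By Baire's theorem, one of the loci contains a nonempty open subset of it. This locus then contains the whole manifold, by analytic continuation.
\end{proof}

A weakly special subvariety $W$ of $\bH_g$ is closed, and it is an orbit of $G(\R)^+$ for a connected semisimple $\Q$-subgroup $G\subset\Sp_{2g}$ which is normal in the generic Mumford--Tate group of $W$, see \cite{Moo}. Suppose that $0<\dim W<n$. Since $\Sp_{2g}$ is almost simple, this Mumford--Tate group is not $\GSp_{2g}$. Hence $W$ lies in a proper Hodge locus.

We use the Ax--Lindemann theorem in the following form.

\begin{theorem}[{Pila--Tsimerman \cite[Lemma 4.1, Theorem 6.1]{PT14}}]\label{AL}
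Let $V\subset\cA_g$ be a closed subvariety. Every connected semialgebraic real analytic submanifold of $\bH_g$ contained in $\pi^{-1}(V)$ lies in a weakly special subvariety contained in $\pi^{-1}(V)$.
\end{theorem}

The next proposition follows an argument of Ullmo \cite{Ull}.

\begin{proposition}\label{Z}
There is a finite union $Y$ of proper Hodge loci such that $Z=\pi(Y)$ has the following property. If some $f\in\bS$ vanishes on a connected semialgebraic set $K\subset\bH_g$ with more than one point, then $K\subset\pi^{-1}(Z)$.
\end{proposition}

\begin{proof}
The connected semisimple subgroups of $\Sp_{2g}(\R)$ fall into finitely many conjugacy classes \cite{Ric}. Hence their orbits of positive dimension in $\bH_g$ form a semialgebraic family. Let $\Sigma$ be the set of $\tau\in\cF$ for which there are such an orbit $O$ through $\tau$ and a form $f\in\bS$ which vanishes on a neighborhood of $\tau$ in $O$. By \S\ref{charts}, the set $\Sigma$ is definable in $\Rae$.

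In this situation $f$ vanishes on all of $O$. By Theorem \ref{AL}, the orbit $O$ lies in a weakly special subvariety of positive dimension on which $f$ vanishes, and hence in a proper Hodge locus. By Lemma \ref{baire}, $\Sigma$ lies in a finite union $Y$ of proper Hodge loci.

Now let $f$ and $K$ be as in the statement, and let $\tau\in K$. Translating by $\Sp_{2g}(\Z)$, we may assume that $\tau\in\cF$. By curve selection, $\tau$ is in the closure of a connected semialgebraic analytic curve contained in $K$. By Theorem \ref{AL}, this curve lies in a weakly special subvariety $W$ on which $f$ vanishes. Since $W$ is closed, it contains $\tau$. Thus $\tau\in\Sigma\subset Y$.
\end{proof}

We fix this $Z$ from now on and write $\widetilde Z=\pi^{-1}(Z)$. Since $Z$ is Zariski closed in $\cA_g$, the Satake embedding shows that $\widetilde Z$ is the common zero set of finitely many modular forms $h_1,\dots,h_l$.

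\subsection{Two inequalities}\label{inequalities}
The first inequality is a quantitative form of Proposition \ref{Z}.

\begin{proposition}\label{loj}
For every $d$ there is $\theta\geq1$ with the following property. Let $\tau\in\cF$, and let $K\ni\tau$ be a compact connected set of complexity at most $d$ with $\rad(K,\tau)\leq r_0$. If
\[
0<t\leq\min\bigl\{\rad(K,\tau),\ \dist(\tau,\widetilde Z),\ e^{-2\pi y(\tau)}\bigr\},
\]
then $\max_K|f|\geq t^\theta$ for every $f\in\bS$.
\end{proposition}

\begin{proof}
It suffices to treat $\tau\in\cF_\sigma$ for a fixed $\sigma$. For $0<t\leq r_0$, let $\Omega_t$ be the set of triples $(f,q,C)$ such that:
\begin{enumerate}
\item[(a)] $f\in\bS$, and $q\in Q_\sigma$ satisfies $|q_j|\geq t$ for all $j$;
\item[(b)] $C\ni0$ is compact and connected, of complexity at most $d$, and $t\leq\rad(C,0)\leq r_0$;
\item[(c)] there is no $w$ with $|w|<t$ and $h_1^\sigma(q\cdot q(w))=\dots=h_l^\sigma(q\cdot q(w))=0$.
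\end{enumerate}
If $q=q(\tau')$, then (c) says that $\dist(\tau',\widetilde Z)\geq t$. Let $\psi(t)$ be the infimum of $1$ and of the numbers
\begin{equation}\label{maxima}
\max_{w\in C}|f^\sigma(q\cdot q(w))|,\qquad(f,q,C)\in\Omega_t.
\end{equation}
The function $\psi$ is nondecreasing. It is definable in $\Ran$, by Lemma \ref{chart} and because the sets $C$ range over a semialgebraic family.

We claim that $\psi(t)>0$. Otherwise there is a sequence $(f_m,q_m,C_m)$ in $\Omega_t$ along which \eqref{maxima} tends to $0$. After passing to a subsequence, it converges to a triple $(f,q,C)$ with $f\in\bS$ and $q\in Q_\sigma\cap(\C^\times)^n$. The set $C$ is connected, contains $0$, and has $\rad(C,0)\geq t$. It is semialgebraic by Theorem \ref{hausdorff}. Write $q=q(\tau')$ and $q_m=q(\tau'_m)$ with $\tau'_m\to\tau'$. By (c), we have $\dist(\tau',\widetilde Z)\geq t$. On the other hand, Lemma \ref{chart} shows that $\tau'+C\subset\bH_g$ and that $f$ vanishes on $\tau'+C$. This contradicts Proposition \ref{Z}, and the claim follows.

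By polynomial boundedness, there are $\theta\geq1$ and $t_0\in(0,r_0]$ such that $\psi(t)\geq t^\theta$ for $t\leq t_0$. We increase $\theta$ so that $r_0^\theta\leq\psi(t_0)$, and the inequality then holds on all of $(0,r_0]$. Finally, under the hypotheses of the proposition, $(f,q(\tau),K-\tau)$ lies in $\Omega_t$ by \eqref{qbound}.
\end{proof}

The second inequality is of Liouville type.

\begin{lemma}\label{liouville}
For every $e$ there is $\kappa>0$ such that $\dist(\tau,\widetilde Z)\geq T^{-\kappa}$ for all $T\geq2$ and all $\tau\in\cF(e,T)\setminus\widetilde Z$.
\end{lemma}

\begin{proof}
The set $\widetilde Z$ is a union of Hodge loci, and $\widetilde Z\cap\cF^+$ is definable in $\Rae$. By Lemma \ref{baire}, the latter is covered by finitely many Hodge loci contained in $\widetilde Z$. We fix finitely many rational equations for each of them.

Let $z\in\widetilde Z$ with $|z-\tau|\leq r_0$. Then $z$ lies on one of these loci and $\tau$ does not. So one of the fixed polynomials $P$ satisfies $P(z)=0$ and $P(\tau)\neq0$. Liouville's inequality gives $|P(\tau)|\geq T^{-O(1)}$. Since $|\tau|\leq T^e$, the mean value inequality gives $|P(\tau)|\leq T^{O(1)}|z-\tau|$. The lemma follows, on taking $\kappa$ large enough that also $2^{-\kappa}\leq r_0$.
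\end{proof}

\section{Proof of the main theorem}\label{proof}
We first prove a statement about all algebraic points of bounded degree in $\cF$. Complex multiplication enters only afterwards.

\begin{theorem}\label{algebraic}
For all $e\geq1$ and $0<\epsilon\leq1$ there are $c,\lambda>0$ such that, for every $f\in\bS$ and every integer $T\geq2$,
\[
\#\bigl\{\tau\in\cF(e,T)\setminus\widetilde Z:\ |f(\tau)|\leq T^{-\lambda}\exp(-\lambda y(\tau))\bigr\}\leq cT^\epsilon.
\]
\end{theorem}

\begin{proof}
Let $d$ and $\lambda_0$ be given by Theorem \ref{count} for $(2n,e,\epsilon)$. Let $\theta$ be given by Proposition \ref{loj} for this $d$, and let $\kappa$ be given by Lemma \ref{liouville}. Choose
\begin{equation}\label{choice}
\lambda>\theta\max\{\lambda_0+\kappa,\,4\pi\}.
\end{equation}
By Northcott's theorem, we may assume that $T^{-\lambda_0}\leq r_0$. By \S\ref{charts}, the sets
\[
X_{f,\delta}=\{\tau\in\cF:\ |f(\tau)|\leq\delta\exp(-\lambda y(\tau))\},\qquad f\in\bS,\ \delta>0,
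\]
form a family definable in $\Rae$. Take $\delta=T^{-\lambda}$. By Theorem \ref{count}, it is enough to show that no $\tau\in X_{f,\delta}(e,T)\setminus\widetilde Z$ is $(d,T^{-\lambda_0})$-algebraic in $X_{f,\delta}$.

Assume for contradiction that $\tau$ is such a point, and let $K\subset X_{f,\delta}$ be the corresponding set. By Lemma \ref{liouville}, we may apply Proposition \ref{loj} with $t=T^{-\lambda_0-\kappa}\exp(-2\pi y(\tau))$. This gives
\[
\max_K|f|\geq T^{-\theta(\lambda_0+\kappa)}\exp(-2\pi\theta y(\tau)).
\]
On the other hand, $y(\tau)\geq g\sqrt3/2$, so every $z\in K$ satisfies $y(z)\geq y(\tau)-g/4\geq y(\tau)/2$. Since $K\subset X_{f,\delta}$, we obtain
\[
\max_K|f|\leq T^{-\lambda}\exp(-\lambda y(\tau)/2).
\]
These two bounds contradict \eqref{choice}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $f\in\bS$ and $\epsilon\leq1$. The entries of $\tau_x$ are algebraic, of degree bounded in terms of $g$. By Pila--Tsimerman \cite[Theorem 3.1]{PT13}, their heights are bounded by a polynomial in $\Delta(x)$ which depends only on $g$. The same then holds for their real and imaginary parts. Hence there are integers $e,b\geq1$ such that $\tau_x\in\cF(e,2^{jb})$ whenever $j\geq1$ and $\Delta(x)<2^j$.

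Let $c_1,\lambda_1$ be given by Theorem \ref{algebraic} for $(e,\epsilon/b)$, and put $\lambda=2b\lambda_1$. Let $x\notin Z$ be a CM point with $2^{j-1}\leq\Delta(x)<2^j$ for which \eqref{mainineq} fails. Since $\exp(y(x))>2$, we have
\[
|f(\tau_x)|\leq\bigl(2^j\exp(y(x))\bigr)^{-b\lambda_1}\leq(2^{jb})^{-\lambda_1}\exp(-\lambda_1y(x)).
\]
By Theorem \ref{algebraic}, there are at most $c_12^{j\epsilon}$ such points. We conclude by summing over the $j$ with $2^{j-1}\leq T$.
\end{proof}

\section{Applications: Galois orbits and approximations}\label{applications}

\subsection{Galois orbits of CM points}
We use the following theorem of Tsimerman \cite[\S5]{Tsi}: there is $\delta>0$, depending only on $g$, such that $[\Q(x):\Q]\gg\Delta(x)^\delta$ for all CM points $x\in\cA_g$. We may assume that $\delta\leq1$.

\begin{proof}[Proof of Corollary \ref{galois}]
Choose a modular form $f$ of norm $1$ which vanishes on $\pi^{-1}(V)$. It is bounded on $\cF^+$, so Cauchy's inequalities give $|f(\tau)|\ll\dist(\tau,\pi^{-1}(V))$ for $\tau\in\cF$. Apply Theorem \ref{main} with $\epsilon\delta/2$ in place of $\epsilon$, and enlarge $Z$ by its finitely many Galois conjugates. Since $\Delta(x')\exp(y(x'))>2$, the implied constant can be absorbed by increasing $\lambda$. We find that $O(T^{\epsilon\delta/2})$ CM points $x'\notin Z$ with $\Delta(x')\leq T$ satisfy \eqref{near}. This proves the second assertion.

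The Galois conjugates of a CM point $x\notin Z$ lie outside $Z$ and have the same discriminant as $x$. So the number of them which satisfy \eqref{near} is
\[
O\bigl(\Delta(x)^{\epsilon\delta/2}\bigr)=O\bigl([\Q(x):\Q]^{\epsilon/2}\bigr).
\]
This is less than $[\Q(x):\Q]^\epsilon$ unless the degree of $x$, and hence $\Delta(x)$, is bounded. By the height bound used in \S\ref{proof}, there are finitely many such $x$. We add them to $Z$ to obtain $Z'$.
\end{proof}

\subsection{Approximations to a compact definable set}

\begin{proof}[Proof of Corollary \ref{approx}]
We may assume that $\epsilon\leq1$. Let $d,\lambda$ be given by Theorem \ref{count}, and let $d'$ be given by Theorem \ref{hausdorff}. Let $X'$ be the union of the compact connected subsets of $X$ which have more than one point and complexity at most $d'$. This is a definable subset of $X^{\mathrm{alg}}$.

For $t\in(0,1)$, consider the pairs $(x,K)$ such that $K\ni x$ is compact and connected, of complexity at most $d$, with $\rad(K,x)=t^\lambda$ and $\dist(x,X')\geq t$. Let $\psi(t)$ be the infimum of $1$ and of the numbers $\max_{z\in K}\dist(z,X)$ over these pairs. Since $\lambda$ is an integer, $\psi$ is definable.

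Suppose that $\psi(t)=0$. As $X$ is compact, some sequence of these pairs converges to a pair $(x,K)$ with $K\subset X$ connected and $\rad(K,x)=t^\lambda$. By Theorem \ref{hausdorff} we have $x\in X'$, which contradicts $\dist(x,X')\geq t$. So $\psi$ is positive.

Apply Theorem \ref{count} to the family $X_\delta=\{z:\dist(z,X)<\delta\}$, and take $\delta=\psi(1/T)$. All but $O(T^\epsilon)$ points $x\in X_\delta(e,T)$ lie in a compact connected set $K\subset X_\delta$ of complexity at most $d$ with $\rad(K,x)=T^{-\lambda}$. For these we have $\max_{z\in K}\dist(z,X)<\psi(1/T)$. By the definition of $\psi$, it follows that $\dist(x,X')<1/T$.
\end{proof}

\end{document}
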